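\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigadd}[bigthm]{Addendum}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{out}{Outline}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
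\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[The coindex of a real variety]{The coindex of a real variety without real points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a real projective variety of dimension $d$ without real points, so that complex conjugation acts freely on $X(\C)$. We show that $X(\C)$ maps equivariantly to the antipodal sphere of dimension $2d+1-\alpha(d+1)$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. For every $d$ this is best possible. Among smooth varieties it is best possible to within one. The result is an analogue for real varieties of the immersion conjecture for manifolds. It is deduced from a vanishing theorem in real motivic homotopy theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The coindex problem}
Let $G$ be the group of order two. The {\it coindex} of a free $G$-space is the least $m$ for which it admits an equivariant map to $S^m$ with the antipodal action \cite{CF}. By a {\it variety} we mean a reduced separated scheme of finite type over $\R$, possibly singular. If a variety $X$ has no real points, then conjugation makes $X(\C)$ a free $G$-space, and we write $\coind(X)$ for its coindex.

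This number also has an algebraic meaning (cf.\ \cite{DL}). Consider the ring of continuous functions $f\colon X(\C)\to\C$ which commute with conjugation. Taking imaginary parts shows that $\coind(X)+1$ is the least number of squares in this ring whose sum is $-1$.

If $\dim X=d$, then general position gives $\coind(X)\le 2d$. Equality holds for the quadric without real points when $d+1$ is a power of two. The problem we consider is to find the largest value of $\coind(X)$ for each $d$.

Lower bounds come from the class
\[
\omega\in H^1(X(\C)/G;\F_2)
\]
of the double cover: if $\omega^m\ne0$, then $\coind(X)\ge m$. For smooth $X$, Benoist and Wittenberg \cite{BW} found relations of Wu type between $\omega$ and the Chern classes, and applied them to the powers of $\omega$ and to the coindex. However, a power of $\omega$, even taken with twisted integer coefficients, is only the primary obstruction to finding an equivariant map. We know of no earlier bound on the coindex, even for smooth projective varieties, whose saving over $2d$ is unbounded.

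Let $\alpha(n)$ denote the number of ones in the binary expansion of $n$.

\begin{bigthm}\label{thm:upper}
Let $X$ be a projective variety of dimension $d$ without real points. Then
\[
\coind(X)\le 2d+1-\alpha(d+1).
\]
\end{bigthm}

\begin{bigthm}\label{thm:lower}
For every $d\ge0$ there is a normal projective variety of dimension $d$ without real points on which
\[
\omega^{2d+1-\alpha(d+1)}\ne0.
\]
Hence the largest coindex in dimension $d$ is exactly $2d+1-\alpha(d+1)$.
\end{bigthm}

\begin{ex}
If $d=2^k-2$, the largest coindex is $2d+1-k$. For instance, when $d=14$ the space $X(\C)$ has dimension $28$, and it always maps equivariantly to $S^{25}$.
\end{ex}

\begin{rem}
There is a parallel with immersion theory. Massey \cite{Ma} showed that the normal Stiefel--Whitney classes of a closed $n$-manifold vanish above degree $n-\alpha(n)$. Cohen \cite{Co} then removed the higher obstructions and obtained immersions in $\R^{2n-\alpha(n)}$. The Wu relations of \cite{BW} correspond to the first of these steps, and Theorem \ref{thm:upper} to the second. We use neither Cohen's theorem nor its method.
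\end{rem}

\subsection{Smooth varieties}
Theorem \ref{thm:upper} also applies to a smooth quasi-projective variety without real points, since a smooth projective compactification of it has no real points either. The varieties which we construct for Theorem \ref{thm:lower} have quotient singularities in general. With smooth examples we lose one dimension.

\begin{bigadd}\label{add:smooth}
For every $d\ge1$ there is a smooth projective variety of dimension $d$ without real points on which $\omega^{2d-\alpha(d+1)}\ne0$.
\end{bigadd}

So the largest coindex among smooth projective varieties is either $2d-\alpha(d+1)$ or $2d+1-\alpha(d+1)$. It is the latter when $d+1$ is a power of two. For other $d$ we do not decide between the two values.

\subsection{A vanishing theorem}
In the range which concerns us, the only obstruction to an equivariant map is an Euler class in stable cohomotopy. Duality moves this class to a low dimensional homotopy group, as in the homotopy theoretic treatment of intersections by Klein and Williams \cite{KW}. The class is therefore detected in a Postnikov section having few homotopy groups. On the other hand, the dual of $X$ is algebraic, and after the appropriate shift it is a connective motivic spectrum. The following result exploits these two facts together.

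Call a spectrum with $G$-action {\it $j$-small} if its homotopy groups are finite $2$-groups which vanish outside the degrees $0,\dots,j$. Such a spectrum $F$ determines a motivic spectrum $F^\flat$ over $\R$, which represents the Borel $F$-cohomology of complex points. Let $\tau_{\ge0}F^\flat$ be its connective cover for the homotopy $t$-structure. Let $L$ be the motivic spectrum obtained from the sphere spectrum by killing all smooth varieties without real points. Precise definitions are given in \S\ref{sec:tools}.

\begin{bigthm}\label{thm:vanish}
If $F$ is $j$-small and $n\ge0$, then
\[
\pi_{n+q,q}(L\wedge\tau_{\ge0}F^\flat)=0\qquad\text{for } q>j+n-\alpha(n).
\]
\end{bigthm}

The idea of killing the varieties without points comes from Vishik's theory of isotropic motives \cite{Vi}, and the case $F=H\F_2$ of Theorem \ref{thm:vanish} follows from a computation of his. The general case does not follow by induction on the Postnikov tower, because $\tau_{\ge0}$ does not preserve cofiber sequences. Our main task is to identify the sheaves which measure this failure and to prove that they obey the same estimate.

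\begin{out}
Section \ref{sec:tools} fixes notation and lists the results we quote. In section \ref{sec:thin} we introduce thin spectra, which are those satisfying the estimate of Theorem \ref{thm:vanish}, and give the basic examples. Section \ref{sec:upper} derives Theorem \ref{thm:upper} from Theorem \ref{thm:vanish}. The latter is proved in section \ref{sec:vanish}. Section \ref{sec:examples} contains the constructions for Theorem \ref{thm:lower} and Addendum \ref{add:smooth}, and can be read independently.
\end{out}

\section{Notation and tools}\label{sec:tools}

\subsection{Equivariant spectra}
A {\it $G$-spectrum} is a genuine one, and a {\it Borel spectrum} is a spectrum with $G$-action. A Borel spectrum $F$ determines a cofree $G$-spectrum $\hat F$, and maps $Y\to\hat F$ correspond to Borel maps $Y\to F$. Let $\sigma$ be the sign representation. There is a cofiber sequence $EG_+\to S^0\to\tilde EG$. For a virtual representation $\xi$ write $\pi_\xi Y=[S^\xi,Y]^G$. Then
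\begin{equation}\label{eq:three}
\begin{aligned}
\pi_\xi(EG_+\wedge Y)&=\pi_0\big((\Sigma^{-\xi}Y)_{hG}\big),\\
\pi_\xi(\hat F)&=\pi_0\big((\Sigma^{-\xi}F)^{hG}\big),\\
\pi_\xi(\tilde EG\wedge Y)&=\pi_{\dim\xi^G}(\Phi Y),
\end{aligned}
\end{equation}
where $\Phi$ denotes geometric fixed points.

\subsection{The Euler class}
Let $Y$ be a finite free $G$-complex. Its {\it $m$-th Euler class} $e_m$ is the stable equivariant homotopy class of
\[
Y_+\to S^0\subset S^{m\sigma}.
\]
This is the stable cohomotopy Euler class of the vector bundle $Y\times_G m\sigma$ over $Y/G$. Sections of the associated sphere bundle are equivariant maps $Y\to S^{m-1}$.

\begin{lem}[{\cite[II, \S4]{CJ}; see also \cite{KW}}]\label{lem:euler}
If $e_m=0$ and $\dim Y\le 2m-3$, then there is an equivariant map $Y\to S^{m-1}$.
\end{lem}

\subsection{Motivic spectra}
Let $\SH(\R)$ be the stable $\infty$-category of motivic spectra over $\R$, with unit $\one$. We put
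\[
Z\tw e:=S^{e,e}\wedge Z.
\]
A {\it field} will always be a finitely generated extension of $\R$. We write $\pi_{p,q}Z(k)$ for the homotopy groups of $Z$ over a field $k$, and omit $k$ when it is $\R$.

We use Morel's homotopy $t$-structure \cite{M1}, \cite{M2}. Its truncations are written $\tau_{\ge i}$ and its homotopy objects $h_i(Z)$. Connective spectra are closed under colimits, extensions and smash products. They include suspension spectra, the spheres $S^{p,q}$ with $p\ge q$, and Thom spectra of virtual bundles of rank zero over smooth varieties.

Objects of the heart are called {\it homotopy modules}. For a homotopy module $A$ put $A(k)_q=\pi_{q,q}A(k)$, so that $h_i(Z)(k)_q=\pi_{i+q,q}Z(k)$. We shall need the following standard facts.
\begin{itemize}
\item The functors $A\mapsto A(k)$ are exact and jointly conservative.
\item $A(k)$ is a graded module over the Milnor--Witt $K$-theory of $k$, and there are transfers for finite extensions. Morphisms of homotopy modules respect both structures.
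\item If $Y$ is smooth and irreducible, then $A(Y)\to A(\R(Y))$ is injective.
\end{itemize}

\begin{defn}
A homotopy module $A$ has {\it level $\le e$} if $A(k)_q=0$ for every field $k$ and every $q>e$.
\end{defn}

This condition passes to subquotients, extensions and filtered colimits. The twist $\tw1$ raises the level by one.

Let $H$ be the spectrum of mod $2$ motivic cohomology, and let $k_*(k)$ be the mod $2$ Milnor $K$-theory of $k$. By Voevodsky \cite{Vo}, $\pi_{*,*}H(k)=k_*(k)[\tau]$, with $\tau\in\pi_{0,-1}$. Set $K:=h_0(H)$. Then $K(k)_q=k_{-q}(k)$, so $K$ has level $\le0$. Moreover
\begin{equation}\label{eq:hH}
K\simeq H/\tau,\qquad h_i(H)\cong K\tw{-i}\quad(i\ge0).
\end{equation}
The unit $-1$ defines a map $\rho\colon\one\to\one\tw1$. It acts on $K$ as multiplication by the symbol $\{-1\}$, and $k_*(\R)=\F_2[\rho]$.

\subsection{Realization}
Taking complex points defines a colimit preserving symmetric monoidal functor $\re$ from $\SH(\R)$ to $G$-spectra, with $\re S^{p,q}=S^{p-q+q\sigma}$ \cite{HO}. For a Borel spectrum $F$, let $F^\flat$ be the value of the right adjoint of $\re$ on $\hat F$. Thus
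\[
[Z,F^\flat]=[\re Z,\hat F]^G,
\]
and $F\mapsto F^\flat$ preserves cofiber sequences.

The spectrum $(H\F_2)^\flat$ represents the mod $2$ Borel cohomology of complex points, which is mod $2$ \'etale cohomology. The cycle class map $H\to(H\F_2)^\flat$ sends $\tau$ to a unit, and by \cite{Vo} it is an isomorphism on the groups $H^{p,q}$ of smooth varieties for $p\le q$. Therefore
\begin{equation}\label{eq:etale}
(H\F_2)^\flat\simeq H[\tau^{-1}].
\end{equation}

\subsection{Cellular spectra}\label{sub:cell}
A motivic spectrum is {\it cellular} if it lies in the localizing subcategory generated by the spheres $S^{q,q}$. The groups $\pi_{*,*}$ over $\R$ detect equivalences between cellular spectra \cite{DI}. The spectrum $H$ is cellular \cite{Ho}, and hence so are $K$ and $H[\tau^{-1}]$.

The generators are compact, and $[S^{q,q},\Sigma^iS^{q',q'}]=0$ for $i>0$ \cite{M1}. So they generate a $t$-structure on cellular spectra whose homotopy objects are the graded modules
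\[
M_i(Z):=\bigoplus_q\pi_{i+q,q}Z
\]
over the ring $\Lambda:=M_0(\one)$. This ring is the Milnor--Witt $K$-theory of $\R$, and $\rho$ is central in it. The heart is equivalent to the category of graded $\Lambda$-modules. We write $T(M)$ for the spectrum corresponding to a module $M$. For example,
\begin{equation}\label{eq:T}
T(\F_2[\rho])=K,\qquad T(\F_2)=C:=\operatorname{cofiber}\big(\rho\colon K\tw{-1}\to K\big).
\end{equation}
A spectrum which is connective for this $t$-structure is connective for the homotopy $t$-structure. The two hearts differ, since $h_1(C)\ne0$.

\subsection{Quadrics}\label{sub:quadrics}
For $a\ge1$, let $Q_a$ be the projective quadric defined by the sum of $2^{a-1}+1$ squares. It is the norm quadric of the symbol $\rho^a$. Call a field $k$ {\it $a$-split} if $\rho^a=0$ in $k_*(k)$. This is equivalent to $Q_a(k)\ne\emptyset$.

Let $\mathcal X_a$ be the \v Cech nerve of $Q_a$, and define
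\[
L_a:=\operatorname{cofiber}(\Sigma^\infty\mathcal X_{a+}\to\one),\qquad L_0:=\one,\qquad L:=\colim_a L_a,
\]
using linear inclusions $Q_a\subset Q_{a+1}$. These spectra are connective. Since $Q_a(\C)$ is a non-empty free $G$-space, $\re L=\tilde EG$.

Suppose $Y$ is smooth and has no real points. By the real Nullstellensatz \cite[\S4.1]{BCR}, $-1$ is a sum of squares on each affine open subset of $Y$. Hence $Y$ maps locally to $Q_a$ for large $a$, and so
\begin{equation}\label{eq:kill}
L\wedge\Sigma^\infty Y_+\simeq0.
\end{equation}
In particular, $L\to L\wedge L_a$ is an equivalence for each $a$.

\begin{notation}
For $a\ge0$, let $N_a\subset K$ and $I_a\subset K$ be the kernel and the image of multiplication by $\rho^a$. Define homotopy modules
\[
R_a:=K/N_a,\qquad V_a:=K/(N_a+I_1),\qquad U_a:=N_a/N_{a-1}\ \ (a\ge1).
\]
\end{notation}

We quote three results about these quadrics.

\begin{thm}[Orlov--Vishik--Voevodsky {\cite[thm.~2.1]{OVV}}]\label{thm:OVV}
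For every field $k$, the group $N_a(k)$ is generated by transfers from finite $a$-split extensions of $k$. The kernel of $k_*(k)\to k_*(k(Q_a))$ is $\rho^ak_*(k)$.
\end{thm}

\begin{thm}[Kahn--Sujatha \cite{KS}]\label{thm:KS}
A class in $k_t(\R(Q_a))$ which is unramified on $Q_a$ is equal to $0$ or to $\rho^t$.
\end{thm}

\noindent(This is trivial for $a=1$ or $t=0$. In general, Kahn and Sujatha show that the unramified part of $H^t(-;\mathbb Q/\Z(t-1))$ for a Pfister quadric in characteristic zero comes from the ground field. Now $Q_a$ is stably birational to a Pfister quadric, $k_t$ injects into $H^t(-;\mathbb Q/\Z(t-1))$ by \cite{Vo}, and $H^t(\R;\mathbb Q/\Z(t-1))$ is generated by $\rho^t$.)

\begin{thm}[Vishik {\cite[\S3]{Vi}}]\label{thm:Vishik}
Let $a\ge1$ and $i\ge0$. Write $i=i_0+2^{a-1}l$ with $0\le i_0<2^{a-1}$, and put $w_a(i)=\alpha(i_0)+l$. Then
\[
h_i(L_a\wedge H)\cong R_a\tw{i-w_a(i)}.
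\]
For $i=0$ the isomorphism is induced by the unit.
\end{thm}

\noindent(Vishik computes the bigraded endomorphism ring of the mod $2$ motive of $L_a$ over a field $k$, which is $\pi_{*,*}(L_a\wedge H)(k)$. It is the free $R_a(k)$-module on the monomials $r_0^{\epsilon_0}\cdots r_{a-2}^{\epsilon_{a-2}}r_{a-1}^l$, where $\epsilon_s\in\{0,1\}$, $l\ge0$, and $r_s$ has bidegree $(2^{s+1}-1,2^s-1)$. The generators are compatible with extension of the field, which gives the statement above.)

\section{Thin spectra}\label{sec:thin}

Put $\beta(i):=i-\alpha(i)$. Since $\alpha$ is subadditive,
\begin{equation}\label{eq:super}
\beta(i)+\beta(i')\le\beta(i+i').
\end{equation}
In particular, $\beta$ is non-decreasing.

\begin{defn}
A connective motivic spectrum $Z$ is {\it $e$-thin} if $h_i(L\wedge Z)$ has level $\le e+\beta(i)$ for all $i\ge0$.
\end{defn}

Thus Theorem \ref{thm:vanish} will follow once we know that $\tau_{\ge0}F^\flat$ is $j$-thin. The next lemma is immediate from long exact sequences and the monotonicity of $\beta$.

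\begin{lem}\label{lem:closure}
The $e$-thin spectra are closed under extensions, suspension and cofibers. If $Z$ is $0$-thin and $e'\le e$, then $Z\tw{e'}$ is $e$-thin.
\end{lem}

\begin{prop}\label{prop:thin}
The homotopy modules $R_a$ $(a\ge0)$ and $U_a$ $(a\ge1)$ are $0$-thin. So are $K$ and $C$.
\end{prop}

\begin{proof}
Set $H_a=L_a\wedge H$ and $H_a'=\tau_{\ge1}H_a$. We have $w_a(i)\ge\alpha(i)$. So by Theorem \ref{thm:Vishik}, or by \eqref{eq:hH} when $a=0$,
\[
h_i(H_a)\cong R_a\tw{q_i}\quad\text{with } q_i\le\beta(i).
\]
Passing to the colimit over $a$ shows that $h_i(L\wedge H)$ has level $\le\beta(i)$. As $L\wedge H_a\simeq L\wedge H$, each $H_a$ is $0$-thin.

Fix $a$. We prove by induction on $n$ that $h_n(L\wedge H'_a)$ and $h_n(L\wedge R_a)$ have level $\le\beta(n)$. The Postnikov tower of $H'_a$ gives $h_n(L\wedge H'_a)$ a finite filtration by subquotients of
\[
h_{n-i}(L\wedge R_a)\tw{q_i},\qquad 1\le i\le n.
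\]
By induction and \eqref{eq:super}, these have level $\le\beta(n-i)+\beta(i)\le\beta(n)$. The assertion for $R_a$ then follows from the exact sequence
\[
h_n(L\wedge H_a)\to h_n(L\wedge R_a)\to h_{n-1}(L\wedge H'_a).
\]
Hence $H'_a$ and $R_a$ are $0$-thin. This covers $K=R_0$, and also $C$ by Lemma \ref{lem:closure}.

The module $U_a$ is the kernel of the projection $R_{a-1}\to R_a$. Thin spectra need not be closed under fibers, so a further argument is required. There is a map of cofiber sequences
\[
\begin{array}{ccccc}
H'_{a-1}&\longrightarrow&H_{a-1}&\longrightarrow&R_{a-1}\\
\downarrow&&\downarrow&&\downarrow\\
H'_a&\longrightarrow&H_a&\longrightarrow&R_a
\end{array}
\]
whose middle vertical arrow becomes an equivalence after smashing with $L$. Therefore
\[
L\wedge U_a\simeq L\wedge\operatorname{cofiber}(H'_{a-1}\to H'_a),
\]
and this cofiber is $0$-thin by Lemma \ref{lem:closure}.
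\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

In this section we assume Theorem \ref{thm:vanish}. Let $X$ be a projective variety of dimension $d$ without real points.

\subsection{The dual of $X$}
Let $D$ be the $G$-spectrum obtained by smashing the Spanier--Whitehead dual of $X(\C)_+$ with $S^{d+d\sigma}$. It is finite and free, and its underlying spectrum is connective. Let
\[
v\colon S^{d+d\sigma}\to D
\]
be the map dual to $X(\C)_+\to S^0$.

\begin{lem}\label{lem:lift}
There is a connective motivic spectrum $P$ with $L\wedge P\simeq0$, and a map $u\colon S^{2d,d}\to P$ whose realization is equivalent to $v$.
\end{lem}

\begin{proof}
Choose a cubical hyperresolution of $X$ \cite[Expos\'e I]{GNPP}. This is a diagram of smooth projective varieties $X_I$ over $X$, indexed by the non-empty subsets $I$ of a finite set, such that
\[
\dim X_I\le d-|I|+1
\]
and $\hocolim_I X_I(\C)\to X(\C)$ is an isomorphism on integral homology. When $X$ is smooth one may take $X$ itself. No $X_I$ has a real point. So the last map is a homology isomorphism of free $G$-spaces, and hence a stable $G$-equivalence.

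Define
\[
P:=S^{2d,d}\wedge\holim_I\,(\Sigma^\infty X_{I+})^\vee,
\]
where $\vee$ denotes the dual, and let $u$ be induced by the maps $X_I\to\operatorname{Spec}\R$. The functor $\re$ preserves finite limits and duals of dualizable objects. Thus it takes $u$ to $v$.

By motivic Atiyah duality \cite{Ri}, a smooth projective variety $Y$ is dualizable, and its dual is the Thom spectrum of $-T_Y$. That spectrum is $(-\dim Y)$-connective. Now $P$ has a finite filtration with quotients
\[
S^{2d,d}\wedge\Sigma^{1-|I|}(\Sigma^\infty X_{I+})^\vee,
\]
and these are connective because $d+1-|I|-\dim X_I\ge0$. Finally, the dual of a dualizable object $Z$ is a retract of $Z^\vee\wedge Z\wedge Z^\vee$. So \eqref{eq:kill} gives $L\wedge P\simeq0$.
\end{proof}

Since $D$ is free, $v$ lifts uniquely to a class $\tilde v\in\pi_{d+d\sigma}(EG_+\wedge D)$.

\begin{prop}\label{prop:null}
Let $F$ be $j$-small, where $0\le j\le\alpha(d+1)-2$. Then every map $f\colon D\to\hat F$ sends $\tilde v$ to zero in $\pi_{d+d\sigma}(EG_+\wedge\hat F)$.
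\end{prop}

\begin{proof}
Let $P'$ be the cofiber of $u$, and put $D'=\re P'$. Since $j<2d$, formula \eqref{eq:three} gives
\[
\pi_{2d,d}F^\flat=\pi_{d+d\sigma}\hat F=0.
\]
So the adjoint $P\to F^\flat$ of $f$ extends over $P'$. Let $f'\colon D'\to\hat F$ be the corresponding extension of $f$. As $P'$ is connective, we obtain a factorization
\[
P'\to\tau_{\ge0}F^\flat\to F^\flat.
\]

The map $P'\to S^{2d+1,d}$ becomes an equivalence after smashing with $L$. Let $c\in\pi_{2d+1,d}(L\wedge P')$ be the class which corresponds to the unit of $L$. Apply Theorem \ref{thm:vanish} with $n=d+1$ and $q=d$. This is allowed, because
\[
j+n-\alpha(n)\le n-2<q.
\]
We find that $c$ maps to zero in $L\wedge\tau_{\ge0}F^\flat$, and hence in $L\wedge F^\flat$. The realization of $c$ generates
\[
\pi_{d+1+d\sigma}(\tilde EG\wedge D')=\pi_{d+1}(\Phi D')=\pi_{d+1}(S^{d+1})=\Z.
\]
It follows that $f'$ induces the zero map on this group.

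The image of $\tilde v$ in $\pi_{d+d\sigma}(EG_+\wedge D')$ maps to zero in $\pi_{d+d\sigma}D'$, since $D'$ is the cofiber of $v$. So this image is the boundary of an element of $\pi_{d+1+d\sigma}(\tilde EG\wedge D')$. By naturality of the boundary map, $f'$ sends it to zero.
\end{proof}

\subsection{Vanishing of the Euler class}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
If $\alpha(d+1)=1$, the assertion is the general position bound. So assume $\alpha(d+1)\ge2$, and set
\[
j=\alpha(d+1)-2,\qquad m=2d-j,\qquad \xi=d+(d-m)\sigma.
\]
Then $\dim\xi=j$. Under duality, the Euler class $e_m$ of $X(\C)$ corresponds to the composite
\[
e\colon S^\xi\to S^{d+d\sigma}\xrightarrow{\,v\,}D,
\]
where the first map is induced by $S^0\subset S^{m\sigma}$.

The group $\pi_\xi D=\pi_0((\Sigma^{-\xi}D)_{hG})$ is finitely generated. After inverting $2$ it injects into the underlying homotopy group $\pi_jD$. Since $m>0$, the underlying class of $e$ is zero. Hence $e$ is killed by a power of $2$.

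Fix $r\ge1$ and let $F$ be the $j$-th Postnikov section of the Borel spectrum underlying $D/2^r$. Then $F$ is $j$-small. The fiber of $D/2^r\to F$ is $j$-connected, so by \eqref{eq:three} the map
\[
\pi_\xi(D/2^r)=\pi_\xi(EG_+\wedge D/2^r)\to\pi_\xi(EG_+\wedge\hat F)
\]
is injective. By Proposition \ref{prop:null}, the image of $e$ in the target is zero. Therefore $e$ is divisible by $2^r$. As $r$ is arbitrary and $e$ is a $2$-primary torsion element of a finitely generated group, $e=0$.

The space $X(\C)$ is a finite free $G$-complex of dimension $2d$. The inequality $2d\le2m-3$ amounts to $\alpha(d+1)\le d$, which holds for $d\ge1$. Lemma \ref{lem:euler} now gives
\[
\coind(X)\le m-1=2d+1-\alpha(d+1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:vanish}}\label{sec:vanish}

We shall compare $\tau_{\ge0}F^\flat$ with the connective cover of $F^\flat$ for the cellular $t$-structure. The two differ by a single homotopy module, which we will filter by twists of the $U_a$. For this we need to know that there are very few morphisms from the modules $U_a$ to the modules $V_c$.

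\subsection{Morphisms}
The inclusion $N_a\subset K$ induces a morphism $s_a\colon U_a\to V_{a-1}$. It fits into an exact sequence
\begin{equation}\label{eq:standard}
0\to U_{a+1}\tw{-1}\xrightarrow{\ \rho\ }U_a\xrightarrow{\ s_a\ }V_{a-1}\to V_a\to0.
\end{equation}
Indeed, $\rho x\in N_b$ if and only if $x\in N_{b+1}$. This gives the injectivity on the left, and also the equality $N_a\cap(N_{a-1}+I_1)=N_{a-1}+\rho N_{a+1}$.

\begin{lem}\label{lem:hom}
Let $\varphi\colon U_a\to V_c\tw t$ be a non-zero morphism, where $a\ge1$, $c\ge0$ and $t\in\Z$. Then $c=a-1$, $t=0$ and $\varphi=s_a$.
\end{lem}

\begin{proof}
Put $E=\R(Q_a)$. Since $\rho^a$ vanishes on $Q_a$, the unit of $K$ defines a section $1\in U_a(Q_a)$. Consider its image
\[
y:=\varphi(1)\in V_c(Q_a)_{-t}\subset V_c(E)_{-t}.
\]
The group on the right is a quotient of $k_t(E)$.

We first note that $y$ determines $\varphi$. If $k$ is $a$-split, then $U_a(k)$ is generated by $1$ as a module over Milnor--Witt $K$-theory. The image of this generator is the pullback of $y$ along a $k$-point of $Q_a$. For an arbitrary field $k$, the group $U_a(k)$ is generated by transfers from $a$-split fields, by Theorem \ref{thm:OVV}. This proves the claim. In particular $y\ne0$, and so $t\ge0$. There are three cases.

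\medskip
\noindent{\it Case 1: $c\ge a$.} Here $N_c(E)=K(E)$, so $V_c(E)=0$. This contradicts $y\ne0$.

\medskip
\noindent{\it Case 2: $c\le a-2$.} The field $E'=E(Q_{c+1})$ is $(c+1)$-split, and hence $(a-1)$-split. So $U_a(E')=0$, and $y$ vanishes over $E'$. Represent $y$ by $x\in k_t(E)$. Over $E'$ the class $x$ lies in $N_c+I_1$, so $\rho^cx$ lies in $\rho^{c+1}k_*(E')=0$. By Theorem \ref{thm:OVV}, $\rho^cx=\rho^{c+1}x'$ for some $x'\in k_*(E)$. Then $x-\rho x'\in N_c(E)$, so $y=0$. This is again a contradiction.

\medskip
\noindent{\it Case 3: $c=a-1$.} Multiplication by $\rho^{a-1}$ defines a monomorphism
\[
V_{a-1}\to(K/I_a)\tw{a-1}.
\]
The sheaf $I_a$ vanishes on every scheme \'etale over $Q_a$, since it vanishes at the generic points. Hence $(K/I_a)(Q_a)=K(Q_a)$. Thus $\rho^{a-1}y$ is a non-zero class in $k_{a-1+t}(E)$ which is unramified on $Q_a$. By Theorem \ref{thm:KS} it equals $\rho^{a-1+t}$. As $\rho^a=0$ over $E$, we must have $t=0$. Then $y$ is the class of $1$, and therefore $\varphi=s_a$.
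\end{proof}

\subsection{Filtrations}
Call a homotopy module {\it $V$-filtered} if it has a finite filtration whose quotients have the form $V_c\tw t$.

\begin{lem}\label{lem:kernel}
Let $B$ be $V$-filtered and let $\delta\colon U_a\tw e\to B$ be a morphism. Then $\coker\delta$ is $V$-filtered, and $\ker\delta\cong U_{a'}\tw{e'}$ for some $a'\ge a$ and $e'\le e$.
\end{lem}

\begin{proof}
We use induction on the length of the filtration, the case $B=0$ being trivial. Let $B'\subset B$ be its last proper step, and let $\delta''$ be the composite of $\delta$ with $B\to B/B'\cong V_c\tw t$. By Lemma \ref{lem:hom}, $\delta''$ is either zero or a twist of $s_a$. So by \eqref{eq:standard} its kernel is $U_a\tw e$ or $U_{a+1}\tw{e-1}$, and its cokernel is $V_c\tw t$ or $V_{c+1}\tw t$.

The inductive hypothesis applies to the restriction $\delta'\colon\ker\delta''\to B'$. We have $\ker\delta=\ker\delta'$, and there is an exact sequence
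\[
0\to\coker\delta'\to\coker\delta\to\coker\delta''\to0.
\]
The lemma follows.
\end{proof}

\begin{prop}\label{prop:torsion}
Let $Y$ be a finite iterated extension of spectra $C\tw e$ with $e\le j+1$. Then $h_1(Y)$ is $j$-thin.
\end{prop}

\begin{proof}
We have $h_0(C)=V_0$ and $h_1(C)=U_1\tw{-1}$, and the other homotopy objects of $C$ vanish. We show by induction on the number of extensions that $h_0(Y)$ is $V$-filtered, and that $h_1(Y)$ has a finite filtration with quotients $U_a\tw{e'}$, where $e'\le j$. A cofiber sequence $Y'\to Y\to C\tw e$ gives an exact sequence
\[
0\to h_1(Y')\to h_1(Y)\to U_1\tw{e-1}\xrightarrow{\,\delta\,}h_0(Y')\to h_0(Y)\to V_0\tw e\to0.
\]
Lemma \ref{lem:kernel}, applied to $\delta$, supplies the inductive step. The conclusion follows from Proposition \ref{prop:thin} and Lemma \ref{lem:closure}.
\end{proof}

\subsection{Comparison of the two covers}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
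A finite abelian $2$-group with $G$-action has a composition series with quotients $\F_2$. So $F$ is a finite iterated extension of the Borel spectra $\Sigma^eH\F_2$ with $0\le e\le j$. By \eqref{eq:etale}, $F^\flat$ is cellular, and
\[
M_i\big((\Sigma^eH\F_2)^\flat\big)\cong\F_2[\rho]\tw{e-i}\qquad(i\in\Z).
\]
Therefore $M_i:=M_i(F^\flat)$ has a finite filtration whose quotients are
\begin{equation}\label{eq:quotients}
\F_2[\rho]\tw e\quad\text{or}\quad\F_2\tw e,\qquad\text{with } e\le j-i.
\end{equation}
By \eqref{eq:T}, $T(M_i)$ is a finite iterated extension of spectra $K\tw e$ and $C\tw e$ with $e\le j-i$. In particular, $h_s(T(M_i))=0$ unless $s=0$ or $1$.

Let $W_i\to F^\flat$ be the $i$-connective cover for the cellular $t$-structure. Then $W_i/W_{i+1}\simeq\Sigma^iT(M_i)$, and $F^\flat$ is the colimit of the $W_i$ as $i\to-\infty$.

\medskip
\noindent{\it Step 1: $W_0$ is $j$-thin.} For each $N$, the spectrum $W_0/W_N$ is $j$-thin by Proposition \ref{prop:thin} and Lemma \ref{lem:closure}. Since $L\wedge W_N$ is $N$-connective, it does not affect $h_i$ for $i<N$. Now let $N$ grow.

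\medskip
\noindent{\it Step 2: the layer in degree $-1$.} Let $M\subset M_{-1}$ be the submodule of elements killed by a power of $\rho$. Intersecting $M$ with the filtration \eqref{eq:quotients} shows that it has a finite filtration with quotients $\F_2\tw e$, $e\le j+1$. Hence $h_1(T(M))$ is $j$-thin by Proposition \ref{prop:torsion}.

Next, replace each step of the filtration of $M_{-1}$ by the submodule of elements which some power of $\rho$ carries into that step. This gives a filtration of $M_{-1}/M$. Each of its quotients is a graded submodule of $\F_2[\rho^{\pm1}]$ which vanishes in large degrees, and so is zero or a twist of $\F_2[\rho]$. Thus $T(M_{-1}/M)$ is an iterated extension of twists of $K$. It therefore lies in the heart of the homotopy $t$-structure.

\medskip
\noindent{\it Step 3: conclusion.} Let $W$ be the fiber of $W_{-1}\to\Sigma^{-1}T(M_{-1}/M)$. There is a cofiber sequence
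\begin{equation}\label{eq:W}
W_0\to W\to\Sigma^{-1}T(M).
\end{equation}
The cofiber of $W\to F^\flat$ is a filtered colimit of finite extensions of $\Sigma^{-1}T(M_{-1}/M)$ and of the spectra $\Sigma^iT(M_i)$ with $i\le-2$. Each of these has $h_s=0$ for $s\ge0$. Hence $\tau_{\ge0}W\simeq\tau_{\ge0}F^\flat$. Since $W_0$ is connective, \eqref{eq:W} now yields a cofiber sequence
\[
W_0\to\tau_{\ge0}F^\flat\to h_1(T(M)).
\]
The outer terms are $j$-thin by Steps 1 and 2, and so the middle term is too. Evaluating $h_n(L\wedge\tau_{\ge0}F^\flat)$ on the field $\R$ gives the theorem.
\end{proof}

\section{Varieties of large coindex}\label{sec:examples}

Throughout this section, write
\[
n=d+1=n_1+\dots+n_\ell,
\]
where the $n_i$ are distinct powers of two. Thus $\ell=\alpha(d+1)$. Homology and cohomology have coefficients in $\F_2$.

\subsection{A join of quadrics}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
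Let $Y_i$ be the quadric defined by the sum of $n_i+1$ squares. It has dimension $d_i=n_i-1$. The quotient $Y_i(\C)/G$ is the Grassmannian of $2$-planes in $\R^{n_i+1}$, and $\omega$ is the first Stiefel--Whitney class of the tautological bundle. Since $n_i$ is a power of two, $\omega^{2d_i}\ne0$ \cite{St}. This settles the case $\ell=1$, so assume $\ell\ge2$.

Let $S\subset\PP^\ell$ be the quadric $s_1^2+\dots+s_\ell^2=s_0^2$. Let $\iota_i$ be the involution of $Y_i$ which changes the sign of one coordinate. The group $\Gamma=(\Z/2)^\ell$ acts on $Y_1\times\dots\times Y_\ell\times S$, its $i$-th generator $\gamma_i$ acting by $\iota_i$ on $Y_i$ and by $s_i\mapsto-s_i$ on $S$. Define
\[
X:=(Y_1\times\dots\times Y_\ell\times S)/\Gamma.
\]
This is a normal projective variety of dimension $\sum d_i+\ell-1=d$.

A real point of $X$ would be represented by a complex point $(y,s)$ whose conjugate is $\gamma(y,s)$ for some $\gamma\in\Gamma$. If $\gamma_i$ did not occur in $\gamma$, then $y_i$ would be real, which is impossible. So $\gamma=\gamma_1\cdots\gamma_\ell$. But then $[s_0:\sqrt{-1}\,s_1:\dots:\sqrt{-1}\,s_\ell]$ is a real point at which the sum of the squares of the coordinates vanishes. Hence $X(\R)=\emptyset$.

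Put $Y=\prod_iY_i(\C)$. Identify $S(\R)$ with the unit sphere in $\R^\ell$, and let $\Delta\subset S(\R)$ be the simplex on which all $s_i\ge0$. Then $X(\C)$ contains the $G$-invariant subspace
\[
J=(Y\times S(\R))/\Gamma,
\]
which has dimension
\[
N=\textstyle\sum2d_i+\ell-1=2d+1-\ell.
\]
It is obtained from $Y\times\Delta$ by identifying $(y,s)$ with $(\iota_iy,s)$ whenever $s_i=0$.

Triangulate $Y$ equivariantly for the $\iota_i$ and conjugation, and give $J/G$ the resulting cell structure. The fixed set of $\iota_i$ on $Y/G$ is nowhere dense. Indeed, $\iota_iy=\bar y$ is impossible because $\ell\ge2$, and $\iota_iy=y$ holds only on a subvariety of positive codimension. So along the face $s_i=0$ the top cells of that face are identified in pairs. It follows that the sum of the $N$-cells of $J/G$ is a cycle, which we denote by $[J/G]$.

Choose smooth equivariant maps $\phi_i\colon Y_i(\C)\to S^{2d_i}$. Since $\omega^{2d_i}\ne0$, a regular value of $\phi_i$ has an odd number of preimages. The formula
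\[
\psi(y,s)=(s_1\phi_1(y_1),\dots,s_\ell\phi_\ell(y_\ell)),\qquad s\in\Delta,
\]
defines an equivariant map $\psi\colon J\to S^N$. A general point of $S^N$ has an odd number of preimages, and $\psi$ is a local homeomorphism at each of them. So the induced map $J/G\to\R P^N$ sends $[J/G]$ to the fundamental class. Therefore $\omega^N$ is non-zero on $J/G$, and hence on $X(\C)/G$.
\end{proof}

\subsection{Smooth examples}

\begin{proof}[Proof of Addendum \ref{add:smooth}]
We begin with a construction of Godeaux--Serre type. Fix $p\ge1$, and consider $\PP^{2p+1}$ with coordinates $x_0,\dots,x_p,y_0,\dots,y_p$ and the involution $(x,y)\mapsto(-x,y)$. The $p+1$ invariant quadrics
\[
x_0^2+\dots+x_p^2-y_0^2,\qquad y_0y_1,\ \dots,\ y_0y_p
\]
meet transversally along a component of their real zero set, which is a sphere $S^p$ with the antipodal action. The system of invariant quadrics has no base points. So a small general real perturbation defines a smooth complete intersection which misses the two fixed copies of $\PP^p$ and still has such a sphere as a real component. Its quotient $Z_p$ is smooth and projective of dimension $p$. It has a real component $\R P^p$, and an \'etale double cover which restricts to $S^p\to\R P^p$.

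Put $Z=\prod_iZ_{n_i}$, and let $M=\prod_i\R P^{n_i}$ be the resulting component of $Z(\R)$. Let $z_i\in H^1_G(Z(\C))$ be the classes of the double covers in Borel cohomology, and put $z=z_1\cdots z_\ell$. The total normal Stiefel--Whitney class of $M$ is $\prod_i(1+z_i+\dots+z_i^{n_i-1})$. Hence
\begin{equation}\label{eq:sw}
\langle\bar w_{n-\ell}(M)\,z,[M]\rangle=1.
\end{equation}

Embed $Z$ in a projective space. By the theorems of Stone--Weierstrass and Bertini, there is a real form $g$ of degree divisible by $4$ which is negative on $M$, is positive on the rest of $Z(\R)$, and cuts out a smooth divisor $X\subset Z$. Then $X$ has dimension $d$ and has no real points. Adjoining $\sqrt g$ gives a double cover of $Z\setminus X$, with class $t$ in Borel cohomology. This class restricts to $\omega$ on $M$ and to zero on the other real components.

Remove from $Z(\C)$ disjoint invariant open tubular neighborhoods of $X(\C)$ and $Z(\R)$, and divide by $G$. The result is a compact $2n$-manifold. Its boundary consists of a circle bundle over $X(\C)/G$, together with the projectivized tangent bundle of $Z(\R)$. The class $t\,\omega^{2d-\ell}z$ has degree $2n-1$, and it evaluates to zero on the whole boundary. Since $t$ is non-zero on the fibers of the circle bundle, we obtain
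\[
\langle\omega^{2d-\ell}z,[X(\C)/G]\rangle=\langle\omega^{(n-1)+(n-\ell)}z,[P(TM)]\rangle.
\]
On $P(TM)$ the class $\omega$ is that of the tautological line bundle, so $\omega^{(n-1)+i}$ pushes forward to $\bar w_i(M)$. By \eqref{eq:sw} the right side is $1$. Therefore $\omega^{2d-\ell}\ne0$ on $X$.
\end{proof}

\end{document}
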